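\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Surgery and metrics of positive Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed simply connected manifold of dimension $n\geq 8$ carries a metric of positive Ricci curvature if it is obtained from the sphere by surgeries of dimension less than $n/3$. The number of surgeries, the embeddings and the framings are arbitrary. For surgeries with parallelizable trace the range extends to $(n-3)/2$.

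Consequently, positive Ricci curvature does not restrict the homotopy type of a simply connected manifold below the middle dimension, and $M\times S^{2m-2}$ admits positive Ricci curvature for every closed simply connected manifold $M$ of dimension $m\geq 4$. Similar results hold for all finite fundamental groups.
\end{abstract}

\maketitle

\section{Introduction and summary}

Much of our understanding of positive scalar curvature rests on the surgery theorem of Gromov--Lawson and Schoen--Yau \cite{GL,SY}. It is the geometric input to the solution of the existence problem for simply connected manifolds \cite{Stolz}. Its parametrized versions produce the elements of infinite order in the homotopy groups of spaces of such metrics found by Hanke, Schick and Steimle \cite{HSS} and by Botvinnik, Ebert and Randal-Williams \cite{BERW}. The introduction of \cite{HSS} closes by asking for analogous classes for positive Ricci curvature.

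We write $\Ric^+(M)$ for the space of metrics of positive Ricci curvature on a closed smooth manifold $M$. Non-trivial homotopy classes in this space and in its moduli spaces have since been constructed, see for example \cite{BWW,KKRW,Frenck}. Much less is known about the more basic question of when $\Ric^+(M)$ is non-empty, because there is no counterpart of the Gromov--Lawson theorem. The available surgery theorems \cite{ShaYang,WraithS,Reiser} require the surgery sphere to be small and to have a neighborhood of a prescribed geometric form. Together with Perelman's gluing techniques they apply to certain connected sums, to boundaries of plumbings along trees and to many highly connected manifolds \cite{Perelman,Burdick,WraithE,CW}. For a general embedded sphere it is not known how to meet their hypotheses.

Our main result is a surgery theorem whose hypotheses are purely topological. Recall that a manifold obtained from $S^n$ by surgeries of dimension at most $j$ is the boundary of a handlebody $W$, which consists of $D^{n+1}$ and handles of index at most $j+1$.

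\begin{theorem}\label{main}
Let $M$ be a closed simply connected manifold of dimension $n\geq 8$ which is obtained from $S^n$ by finitely many surgeries of dimension at most $j$. Then $M$ admits a metric of positive Ricci curvature in each of the following cases:
\begin{itemize}
\item[a)] $j<n/3$;
\item[b)] $j\leq (n-3)/2$, and the handlebody $W$ is parallelizable.
\end{itemize}
\end{theorem}

The surgery spheres may run over the earlier handles in any way, so the class of manifolds obtained in a fixed dimension is very large.

\begin{cor}\label{skeleta}
Let $K$ be a finite simply connected CW complex of dimension $k$ and let $n\geq\max(2k+1,8)$. Then there are a closed $n$-manifold $M$ of positive Ricci curvature and an $(n-k)$-connected map $M\to K$. If moreover $n\geq 3k-2$, the stable tangent bundle of $M$ can be taken to be the pull-back of any given vector bundle over $K$.
\end{cor}

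Thus, for simply connected $n$-manifolds, positive Ricci curvature places no restriction on homotopy groups, torsion, cup products, Massey products or cohomology operations in degrees up to $(n-3)/2$.

By Myers' theorem a closed manifold of positive Ricci curvature has finite fundamental group. Our method applies to all such groups.

\begin{theorem}\label{finite}
Let $\pi$ be a finite subgroup of $U(N)$, where $N\geq 2$. Let $k\geq 3$ and $n\geq N^2+(N+1)k$. Then every closed connected manifold with fundamental group $\pi$ which is obtained from $S^n$ by surgeries of dimension less than $k$ admits a metric of positive Ricci curvature.
\end{theorem}

The bound on $n$ has to depend on $\pi$. Every finite group is realized by surgeries of dimensions $0$ and $1$, whereas by \cite{KW} the fundamental group of a closed $n$-manifold of non-negative Ricci curvature has a generating set whose size is bounded in terms of $n$.

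It follows that after stabilization by spheres Myers' theorem is the only obstruction, and that the dimension of the sphere can be bounded in advance.

\begin{cor}\label{stable}
Let $M$ be a closed connected manifold of dimension $m\geq 4$.
\begin{itemize}
\item[a)] If $M$ is simply connected and $q\geq 2m-2$, then $M\times S^q$ admits a metric of positive Ricci curvature.
\item[b)] If $\pi_1(M)$ is a finite subgroup of $U(N)$, where $N\geq 2$, the same holds for $q\geq N(N+m)$.
\end{itemize}
Both statements remain true for the total space of any linear $S^q$-bundle over $M$.
\end{cor}

\begin{proof}
A linear $D^{q+1}$-bundle over $M$ has a handle decomposition with one $0$-handle and with all indices at most $m$. Apply Theorem \ref{main} a) or Theorem \ref{finite} to its boundary, with $n=m+q$.
\end{proof}

For simply connected spin $5$-manifolds and an unspecified $q$ depending on $M$, this was shown by Reiser and Tripaldi \cite{RT}. They construct metrics of positive Bakry--\'Emery Ricci curvature on $M$ and apply a theorem of Lott \cite{Lott}; see also \cite{Li} for homotopy spheres. In that approach $q$ is determined by the size of the weight function. We do not construct any weighted metric on $M$ itself.

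Let us return to spaces of metrics. Frenck \cite{Frenck}, building on \cite{HSS,KKRW}, found elements of infinite order in $\pi_k(\Ric^+(M))$ for many spin manifolds, under the assumption that this space is non-empty. For the manifolds above that assumption can now be dropped.

\begin{cor}\label{spaces}
For each $k\geq 1$ there is a number $n(k)$ with the following property. Let $M$ be a spin manifold as in Theorem \ref{main} a) with a non-zero rational Pontryagin class, where $n\geq n(k)$ and $n+k+1$ is divisible by four. Then $\Ric^+(M)$ is non-empty, and $\pi_k(\Ric^+(M),g_0)$ contains an element of infinite order for every $g_0$.
\end{cor}

\begin{proof}
By \cite{Frenck}, a closed simply connected $n$-manifold with a non-zero rational Pontryagin class is the fiber of a smooth bundle $P\to S^{k+1}$ with $\hat A(P)\neq0$, provided that $n$ is large compared to $k$ and $4$ divides $n+k+1$. Pull back a metric $g_0\in\Ric^+(M)$, which exists by Theorem \ref{main}, along the clutching map $S^k\to\Diff(M)$. By \cite[Proposition 2.2 and the proof of Corollary 1.6]{HSS} the resulting class has infinite order even in the space of positive scalar curvature metrics.
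\end{proof}

The proofs of Theorems \ref{main} and \ref{finite} use the following notion. For a Riemannian metric $g$ and a smooth function $f$ we consider the Bakry--\'Emery tensor with parameter two,
\[
\Ric(g,f)=\Ric_g+\nabla^2f-\tfrac12\,df\otimes df .
\]

\begin{defn}
A compact manifold $X$, possibly with boundary, is \emph{Ricci-convex} if it carries a pair $(g,f)$ such that $\Ric(g,f)>0$ and $\partial X$ is strictly convex. No boundary condition is imposed on $f$.
\end{defn}

A compact submanifold $Z\subset Y$ is \emph{neat} if $\partial Z=Z\cap\partial Y$ and $Z$ is transverse to $\partial Y$. Its \emph{exterior} is obtained from $Y$ by removing an open tubular neighborhood of $Z$ and rounding the corner. The geometric core of the paper is the following statement.

\begin{theorem}\label{technical}
Let $Y$ be Ricci-convex and let $Z\subset Y$ be a neat submanifold of codimension at least three with trivial normal bundle. Then the exterior of $Z$ is Ricci-convex.
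\end{theorem}

Nothing is assumed about the size, the curvature or the second fundamental form of $Z$. The parameter of the Bakry--\'Emery tensor is the same before and after the operation. Hence the theorem can be applied any number of times.

To deduce Theorem \ref{main} we do not carry out the given surgeries one after the other. Using Wall's theory of thickenings \cite{WallT}, we write $W$ as a disc bundle over a compact domain $X$ in a sphere $S^p$. Because $X$ is simply connected, $S^p$ is obtained from $X$ by attaching handles of index at least three. Starting from the round sphere, we remove the cocores of these handles by Theorem \ref{technical} and conclude that $X$ is Ricci-convex. The function $f$ then determines the radius of the fiber spheres in $\partial W$.

Several ingredients come from earlier work. When $Z$ is a finite set, Theorem \ref{technical} corresponds to the construction of Sha and Yang \cite{ShaYang}. That a small sphere factor, or a weight, permits local changes of topology was exploited by Hupp, Naber and Wang \cite{HNW} and by Reiser and Tripaldi \cite{RT}. The latter treat connected sums and, for infinite parameter, surgery on round totally geodesic spheres. The conformal transformation in Lemma \ref{conformal} is the time change studied by Sturm \cite{Sturm}, and slowly varying cones appear in \cite{Perelman,CN}. The passage from weights to sphere bundles follows Nash \cite{Nash} and Lott \cite{Lott}.

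We do not prove that surgery on an arbitrary manifold of positive Ricci curvature preserves this condition. It also remains open whether Theorem \ref{main} holds for all surgeries of codimension at least three, and whether it has a fiberwise version allowing birth-death singularities, as in \cite[Section 3]{HSS}.

\section{Weighted metrics and convex boundaries}

The second fundamental form of a boundary is $\II(v,w)=g(\nabla_v\nu,w)$, where $\nu$ is the outward unit normal, and strict convexity means $\II>0$. The Laplacian is $\Delta=\tr\nabla^2$. All manifolds in this section and the next have dimension at least two.

For $q\geq2$ and $\phi=e^{-f/q}$ we have
\begin{equation}\label{weight}
\Ric_g-q\,\frac{\nabla^2\phi}{\phi}=\Ric_g+\nabla^2f-\frac1q\,df\otimes df\ \geq\ \Ric(g,f),
\end{equation}
with equality for $q=2$.

The first two lemmas allow us to pass from convex to totally geodesic boundaries and back.

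\begin{lem}\label{double}
A Ricci-convex manifold $Y$ carries a pair $(g,f)$ with $\Ric(g,f)>0$ such that $g$ extends to a smooth reflection invariant metric on the double of $Y$.
\end{lem}

No symmetry is claimed for $f$.

\begin{proof}
Start with a pair $(g,f)$ as in the definition. In a collar of $\partial Y$ write $g=dt^2+g_t$ with $t\leq0$. By strict convexity there is $\mu>0$ such that $g_t'\geq\mu g_t$ for $t$ near $0$. The second $t$-derivative of the metric enters $\Ric(g,f)$ only through the summand
\[
-\tfrac12(\tr_{g_t}g_t'')\,dt^2-\tfrac12\,g_t'' .
\]
The remaining terms are smooth expressions in $g_t$, $g_t'$, their derivatives along $\partial Y$, and the $2$-jet of $f$.

Fix a smooth non-decreasing function $\chi_0\colon[-1,0]\to[0,1]$ which vanishes near $-1$ and equals $(1+2t)e^{-t}$ near $0$. For small $\eps>0$ put $\omega(t)=e^{t/\eps}\chi_0(t/\eps)$ on $[-\eps,0]$. Then $0\leq\omega\leq1$ and $\omega'\geq\omega/\eps$. Define $\sigma$ by $\sigma(-\eps)=-\eps$ and $\sigma'=1-\omega$. We have $-\eps\leq\sigma(t)\leq t$. Moreover $\sigma(t)=t$ near $-\eps$ and $\sigma(t)=\sigma(0)-t^2/\eps$ near $0$. Hence $\tilde g=dt^2+g_{\sigma(t)}$ fits together with $g$ and doubles smoothly.

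The first two $t$-derivatives of $g_{\sigma(t)}$ are $(1-\omega)g'_\sigma$ and $(1-\omega)^2g''_\sigma-\omega'g'_\sigma$. Therefore
\[
\Ric(\tilde g,f)\geq\Ric(g,f)+\left(\tfrac{\mu}{2}\,\omega'-C\omega-C\eps\right)\tilde g
\]
with $C$ independent of $\eps$. As $\omega'\geq\omega/\eps$, the right hand side is positive for small $\eps$.
\end{proof}

\begin{lem}\label{corner}
Let $X$ be a compact manifold with corners whose boundary consists of two faces $F_0$ and $F_1$, meeting in a possibly empty corner of codimension two. Assume that $\Ric(g,f)>0$, that $F_0$ is totally geodesic and that $F_1$ is strictly convex. Then the manifold obtained from $X$ by rounding the corner is Ricci-convex.
\end{lem}

\begin{proof}
Let $\rho_i\colon X\to(-\infty,0]$ be a defining function for $F_i$. After replacing $g$ by $e^{2\eps\rho_0}g$ for small $\eps>0$, both faces are strictly convex and $\Ric(g,f)$ is still positive. After replacing $\rho_i$ by $e^{\Lambda\rho_i}-1$ for large $\Lambda$, we have $\nabla^2\rho_i>0$ on $\{\rho_i\geq-2\delta\}$ for all small $\delta>0$.

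Choose a smooth even convex function $\theta$ with $\theta(t)=|t|$ for $|t|\geq\delta$, and put
\[
\rho=\tfrac12\bigl(\rho_0+\rho_1+\theta(\rho_0-\rho_1)\bigr).
\]
Then $d\rho=a_0\,d\rho_0+a_1\,d\rho_1$ with $a_i\geq0$ and $a_0+a_1=1$, and $\nabla^2\rho\geq a_0\nabla^2\rho_0+a_1\nabla^2\rho_1$. At a point with $\rho=0$ and $a_i>0$ we have $\rho_i\geq-2\delta$. Since $d\rho_0$ and $d\rho_1$ are linearly independent near the corner, it follows for small $\delta$ that $d\rho\neq0$ and $\nabla^2\rho>0$ along $\{\rho=0\}$. So $\{\rho\leq0\}$ is a rounding of $X$ with strictly convex boundary.
\end{proof}

The next lemma converts a superharmonic function into a gain of curvature in all directions. It is a form of the time change formula of \cite{Sturm}.

\begin{lem}\label{conformal}
Let $(g,f)$ be given on a manifold of dimension $p\geq3$, let $V$ be a positive smooth function, and put
\[
\kappa=\tfrac12\,p(p-2),\qquad u=\kappa^{-1}\log V,\qquad \hat g=e^{2u}g,\qquad \hat f=f+(p-2)u .
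\]
Then, with all terms on the right computed with respect to $g$,
\[
\Ric(\hat g,\hat f)\geq\Ric(g,f)+\frac{-\Delta V-(p+1)|df|\,|dV|}{\kappa V}\;g .
\]
\end{lem}

\begin{proof}
The standard formulas \cite[Theorem 1.159]{Besse} give
\begin{align*}
\Ric_{\hat g}&=\Ric_g-(p-2)(\nabla^2u-du\otimes du)-\bigl(\Delta u+(p-2)|du|^2\bigr)g,\\
\hat\nabla^2\hat f&=\nabla^2\hat f-du\otimes d\hat f-d\hat f\otimes du+\langle du,d\hat f\rangle\,g .
\end{align*}
In the sum the Hessian of $u$ cancels, and we obtain
\begin{multline*}
\Ric(\hat g,\hat f)=\Ric(g,f)-\bigl(\Delta u-\langle du,df\rangle\bigr)g\\
-\kappa\,du\otimes du-\tfrac p2\,(du\otimes df+df\otimes du).
\end{multline*}
Now use $du\otimes du\leq|du|^2g$ and $\Delta u+\kappa|du|^2=\Delta V/(\kappa V)$.
\end{proof}

\section{Disc bundles and metrics of positive Ricci curvature}

Let $(Y,g)$ be a Riemannian manifold and let $E\to Y$ be a Euclidean vector bundle of rank $q+1$, equipped with a metric connection of curvature $\Omega$. A positive function $w$ on $Y$ defines a metric $g\oplus w^2ds_q^2$ on the sphere bundle $S(E)$. Its horizontal spaces are given by the connection and its fibers are round of radius $w$.

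By the formulas for Riemannian submersions and warped products \cite[9.36 and 9.106]{Besse}, the Ricci tensor of this metric is the sum of a block diagonal tensor and an error term. The horizontal block and the eigenvalue of the vertical block are
\begin{equation}\label{blocks}
\Ric_g-q\,\frac{\nabla^2w}{w}\qquad\text{and}\qquad(q-1)\,\frac{1-|dw|^2}{w^2}-\frac{\Delta w}{w}.
\end{equation}
The error term has norm at most
\begin{equation}\label{error}
C\bigl(w^2|\Omega|^2+w|\nabla\Omega|+|dw|\,|\Omega|\bigr),
\end{equation}
where $C$ depends only on the dimensions.

We also use Perelman's gluing theorem \cite[Section 4]{Perelman}, of which a detailed proof is given in \cite{BWW}. It states that if two compact manifolds of positive Ricci curvature are glued along an isometry of their boundaries, and if the sum of the two second fundamental forms is positive definite, then the resulting closed manifold admits a smooth metric of positive Ricci curvature.

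\begin{prop}\label{cap}
Let $X$ be Ricci-convex and let $E\to X$ be a Euclidean vector bundle of rank $q+1\geq3$. Then the boundary
\[
\partial D(E)=S(E)\cup D(E|_{\partial X})
\]
of its disc bundle admits a metric of positive Ricci curvature.
\end{prop}

\begin{proof}
Let $(g,f)$ be as in the definition and choose $\mu>0$ with $\II\geq\mu g$ on $\partial X$. By \eqref{weight} the function $\phi=e^{-f/q}$ satisfies the linear inequality
\begin{equation}\label{linear}
\phi\,\Ric_g-q\,\nabla^2\phi>0 .
\end{equation}

We first arrange that $\phi$ is constant on $\partial X$. Let $t$ be the distance to $\partial X$ and put $\psi=t-t^2+\delta$. By convexity of the boundary, $\nabla^2\psi=(1-2t)\nabla^2t-2\,dt^2$ is negative definite near $\partial X$. So there is $t_0>0$ such that $\psi$ satisfies \eqref{linear} on $\{t\leq t_0\}$ for all small $\delta>0$. Choose $\Lambda$ with $\Lambda(t_0-t_0^2)>2\max\phi$, and then $\delta$ with $\Lambda\delta<\frac12\min\phi$. Let $\theta$ be a smooth concave function on $(0,\infty)$ which equals $\min(\,\cdot\,,1)$ outside $[\frac12,2]$. The function $m(a,b)=b\,\theta(a/b)$ is positive, concave, homogeneous of degree one and non-decreasing in both variables. Hence $\tilde\phi=m(\phi,\Lambda\psi)$ satisfies
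\[
\tilde\phi\,\Ric_g-q\nabla^2\tilde\phi\geq\partial_am\cdot(\phi\,\Ric_g-q\nabla^2\phi)+\Lambda\,\partial_bm\cdot(\psi\,\Ric_g-q\nabla^2\psi)>0 .
\]
It equals $\phi$ near $\{t=t_0\}$ and $\Lambda\psi$ near $\partial X$. We replace $\phi$ by $\tilde\phi$ in the collar and rescale so that $\phi=1/\sqrt2$ on $\partial X$.

Fix a metric connection on $E$ which near the boundary is pulled back from $\partial X$. For small $\varrho>0$ equip $S(E)$ with the metric $g\oplus\varrho^2\phi^2ds_q^2$. The horizontal block in \eqref{blocks} is positive and independent of $\varrho$. The vertical block tends to infinity as $\varrho\to0$, because $q\geq2$, and the error \eqref{error} tends to zero. So this metric has positive Ricci curvature for small $\varrho$, which finishes the proof if $\partial X$ is empty. Otherwise we note that the second fundamental form of $\partial S(E)$ is block diagonal. It is at least $\mu$ on horizontal unit vectors and equals $\partial_\nu\phi/\phi$, which is independent of $\varrho$, on vertical unit vectors.

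On $D(E|_{\partial X})$ we use a radial coordinate $t\in[0,t_1]$ with $t_1=\pi\varrho/4$, and the metric
\[
\bigl(dt^2+a(t)^2g|_{\partial X}\bigr)\oplus w(t)^2ds_q^2,\qquad
a(t)=1+\frac{\mu\,(t_1^2-t^2)}{2\varrho},\qquad w(t)=\varrho\sin\frac t\varrho .
\]
It is smooth along the zero section, and its boundary is isometric to that of $S(E)$. For small $\varrho$ we have
\[
1\leq a\leq2,\qquad -\mu\leq a'\leq0,\qquad a''=-\mu/\varrho,\qquad 0\leq w'\leq1,\qquad w''=-w/\varrho^2 .
\]
It follows that the error \eqref{error} is bounded independently of $\varrho$. With $p=\dim X$, the values of \eqref{blocks} on $\partial_t$, on unit vectors tangent to $\partial X$ and on vertical unit vectors are
\begin{align*}
-(p-1)\frac{a''}{a}-q\frac{w''}{w}&\geq\frac q{\varrho^2},\\
-\frac{a''}{a}-q\frac{a'w'}{aw}+O(1)&\geq\frac{\mu}{2\varrho}-O(1),\\
(q-1)\frac{1-w'^2}{w^2}-\frac{w''}{w}-(p-1)\frac{a'w'}{aw}&\geq\frac q{\varrho^2},
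\end{align*}
and there are no mixed terms between these directions. So for small $\varrho$ the Ricci curvature is at least $1$ where $t>0$, and by continuity everywhere.

The second fundamental form at $t=t_1$ is block diagonal, with eigenvalue $a'(t_1)=-\pi\mu/4$ on horizontal vectors and $1/\varrho$ on vertical vectors. For small $\varrho$ the sum of the two second fundamental forms is therefore positive definite, and Perelman's theorem applies.
\end{proof}

\section{Thickenings and their boundaries}

In this section we assume Theorem \ref{technical} and deduce Theorems \ref{main} and \ref{finite} and Corollary \ref{skeleta}. Recall that a map of connected spaces is $2$-connected if it is bijective on $\pi_1$ and surjective on $\pi_2$.

\begin{prop}\label{domain}
Let $B$ be a closed connected manifold of dimension $p\geq6$ with positive Ricci curvature. Let $X\subset B$ be a compact connected submanifold of codimension zero with connected boundary. Assume that $\pi_1(\partial X)\to\pi_1(X)$ is an isomorphism and that $X\to B$ is $2$-connected. Then $X$ is Ricci-convex.
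\end{prop}

\begin{proof}
The manifold $C=B\setminus\operatorname{int}X$ is connected. By van Kampen's theorem the inclusions identify the fundamental groups of $\partial X$, $X$, $C$ and $B$. The Hurewicz theorem and excision in the universal coverings give
\[
\pi_2(C,\partial X)\cong H_2(\widetilde C,\partial\widetilde X)\cong H_2(\widetilde B,\widetilde X)\cong\pi_2(B,X)=0 .
\]
So the pair $(C,\partial X)$ is $2$-connected. By \cite[Theorem 3]{WallG}, a bordism of dimension $p$ which is $i$-connected relative to its incoming boundary, where $i\leq p-4$, has a handle decomposition without handles of index at most $i$. Hence there is a filtration
\[
X=Y_0\subset Y_1\subset\dots\subset Y_\ell=B
\]
in which each $Y_i$ is obtained from $Y_{i-1}$ by attaching a collar and one handle of index at least three. The cocore of this handle is a neat disc in $Y_i$ whose codimension is the index, and its exterior is diffeomorphic to $Y_{i-1}$. The manifold $B$ is Ricci-convex, with $f=0$. The claim follows from Theorem \ref{technical} by descending induction on $i$.
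\end{proof}

Let $K$ be a finite connected CW complex of dimension at most $k$ and let $m\geq\max(k+3,6)$. An \emph{$m$-thickening} of $K$ is a compact smooth $m$-manifold $W$ with a simple homotopy equivalence $K\to W$, such that $\partial W$ is connected and $\pi_1(\partial W)\to\pi_1(W)$ is an isomorphism. For example, a connected $m$-dimensional handlebody with handles of index at most $k$ is a thickening of the complex formed by their cores. We need two results of Wall \cite{WallT}.

\begin{enumerate}
\item\label{embed} (Embedding theorem) Let $\iota\colon K\to B$ be a $(2k-m+1)$-connected map to an $m$-manifold. Then there is an $m$-thickening $X\subset B$ of $K$ such that $K\to X\subset B$ is homotopic to $\iota$.
\item\label{classify} (\cite[Proposition 5.1]{WallT}) If $m>2k$, the stable tangent bundle defines a bijection from the set of equivalence classes of $m$-thickenings of $K$ to $[K,BO]$. In particular, two $m$-thickenings with the same stable tangent bundle are diffeomorphic.
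\end{enumerate}

\begin{theorem}\label{thick}
Let $k\geq3$ and $n\geq8$, and let $W$ be an $(n+1)$-thickening of a complex $K$ of dimension at most $k$. Then $\partial W$ admits a metric of positive Ricci curvature in each of the following cases:
\begin{itemize}
\item[a)] $K$ is simply connected and $n\geq3k-2$;
\item[b)] $K$ is simply connected, $W$ is stably parallelizable and $n\geq2k+1$;
\item[c)] $\pi=\pi_1(K)$ is a finite subgroup of $U(N)$, $N\geq2$, and $n\geq N^2+(N+1)k$.
\end{itemize}
\end{theorem}

\begin{proof}
We first choose a closed manifold $B$ of positive Ricci curvature and dimension $p\geq\max(2k-1,k+3)$, together with a $2$-connected map $\iota\colon K\to B$.

In cases a) and b) let $B=S^p$ with $p=\max(2k-1,6)$, and let $\iota$ be constant.

In case c) put $l=\lfloor k/2\rfloor$ and consider the Stiefel manifold $U(N+l)/U(l)$. It is $2l$-connected, and its dimension $p=N^2+2Nl$ satisfies $2k+2\leq p\leq N^2+Nk$. Its normal homogeneous metric has positive Ricci curvature \cite{Nash}, and $U(N)$ acts freely and isometrically from the right. Let $B$ be the quotient by $\pi$. Then $\pi_2(B)=0$ and $B\to K(\pi,1)$ is $(2l+1)$-connected. Since $k\leq2l+1$, the classifying map $K\to K(\pi,1)$ lifts to a map $\iota\colon K\to B$, and this map is $2$-connected.

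Put $r=n+1-p$. The hypotheses give $r\geq3$ in all cases, and $r\geq k$ in cases a) and c). By (\ref{embed}) the map $\iota$ is realized by a $p$-thickening $X\subset B$, which is Ricci-convex by Proposition \ref{domain}. There is a vector bundle $E\to X$ of rank $r$ such that $TX\oplus E$ and $TW$ pull back to stably isomorphic bundles over $K$. In case b) we take the trivial bundle. In cases a) and c) we use that $BO(r)\to BO$ is $r$-connected.

Now $D(E)$, with its corner rounded, and $W$ are $(n+1)$-thickenings of $K$ with the same stable tangent bundle, and $n+1=p+r>2k$. By (\ref{classify}) they are diffeomorphic. Proposition \ref{cap} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{finite}]
For Theorem \ref{main} put $k=\lfloor(n+2)/3\rfloor$ in case a) and $k=\lfloor(n-1)/2\rfloor$ in case b). For Theorem \ref{finite} use the given $k$. In each case $3\leq k\leq n-2$, and $M$ bounds a connected handlebody $W$ with handles of index at most $k$. This is a thickening with $\pi_1(W)\cong\pi_1(M)$, and the corresponding case of Theorem \ref{thick} applies.
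\end{proof}

\begin{proof}[Proof of Corollary \ref{skeleta}]
By (\ref{classify}) there is an $(n+1)$-thickening $W$ of $K$ whose stable tangent bundle is trivial or, for the second statement, is the given one. By Theorem \ref{thick}, applied with $\max(k,3)$ in place of $k$, the manifold $M=\partial W$ admits positive Ricci curvature. Both $M$ and $W$ are simply connected, and $H_i(W,M)\cong H^{n+1-i}(K)=0$ for $i\leq n-k$. So $M\to W\simeq K$ is $(n-k)$-connected.
\end{proof}

\section{Proof of Theorem \ref{technical}}

Let $p=\dim Y$, let $c\geq3$ be the codimension of $Z$ and put $d=p-c$. The proof has two steps. First we deform $(g,f)$ on $Y\setminus Z$ to an explicit conical model near $Z$. The curvature gained is of order $r^{-2}$, where $r$ is the distance to $Z$, and it dominates all terms coming from the geometry of $Z$. Then we slowly vary the exponents of the model until a tube around $Z$ becomes a convex boundary for its exterior.

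Choose $(g,f)$ as in Lemma \ref{double} and let $\widehat Y$ be the double of $Y$. After an isotopy $Z$ is a product in the collar, so that its double $\widehat Z\subset\widehat Y$ is a closed submanifold. It has a reflection invariant orthonormal normal framing. If $Y$ is closed we put $\widehat Y=Y$ and $\widehat Z=Z$. We extend $f$ to a smooth function on $\widehat Y$ in any way. All metrics constructed below are reflection invariant, so that $\partial Y$ remains totally geodesic. Curvature inequalities are asserted only over $Y$.

The normal exponential map identifies a neighborhood of $\widehat Z$ with $\widehat Z\times D^c_{r_0}$. Let $r$ be the radial coordinate and let $g_Z$ be the metric induced on $\widehat Z$. Let $f_Z$ be the restriction of $f$ to $\widehat Z$, regarded as a function on this neighborhood. The product metric
\[
g_0=dr^2+r^2ds_{c-1}^2+g_Z
\]
agrees with $g$ along $\widehat Z$. By the Gauss lemma $\partial_r$ is the gradient of $r$ for both metrics. Let $\kappa\geq\frac32$ be the constant of Lemma \ref{conformal} and put $\lambda=1/(2\kappa-1)$.

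\begin{lem}\label{cone}
There is a pair $(\hat g,\hat f)$ on $\widehat Y\setminus\widehat Z$ such that $\hat g$ is reflection invariant, $\Ric(\hat g,\hat f)>0$ on $Y\setminus Z$, and near $\widehat Z$
\begin{equation}\label{model}
\hat g=ds^2+h(s)^2ds_{c-1}^2+b(s)^2g_Z,\qquad\hat f=f_Z-2\log\phi(s).
\end{equation}
Here $s$ is a positive multiple of a positive power of $r$, and for some constant $A>0$
\[
h=\frac s{1+\lambda},\qquad b=A\,s^{-\lambda},\qquad\phi=b^{-(p-2)/2}.
\]
\end{lem}

\begin{proof}
Fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For small $\delta>0$ put
\[
g_1=g+\chi(r/\delta)(g_0-g),\qquad f_1=f+\chi(r/\delta)(f_Z-f).
\]
In what follows $C$ denotes constants independent of $\delta$. Since $g_0-g$ and $f_Z-f$ vanish along $\widehat Z$, the pairs $(g_1,f_1)$ converge uniformly to $(g,f)$ as $\delta\to0$. They are bounded in $C^1$, and their second derivatives are bounded by $C/\delta$. Consequently
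\begin{equation}\label{loss}
\Ric(g_1,f_1)\geq-\frac Cr\,g_1\qquad\text{for }0<r\leq2\delta,
\end{equation}
while $(g_1,f_1)=(g,f)$ for $r\geq2\delta$. The gradient of $r$ for $g_1$ is still the unit vector field $\partial_r$, and
\[
\Delta_{g_1}r=\frac{c-1}{r}+\partial_r\log\frac{d\mathrm{vol}_{g_1}}{d\mathrm{vol}_{g_0}} .
\]
The last term is bounded by $C$. For a function $V$ of $r$, the numerator $LV=-\Delta_{g_1}V-(p+1)|df_1|\,|dV|$ appearing in Lemma \ref{conformal} therefore satisfies
\[
LV\geq-V''-\frac{c-1}{r}\,V'-C|V'| .
\]
For $V=r^{-1/2}$ the first two terms add up to $\frac{2c-5}{4}\,r^{-5/2}$. Because $c\geq3$, there is $r_1<r_0/2$, independent of $\delta$, such that $L(r^{-1/2})\geq\frac18r^{-5/2}$ for $r\leq r_1$.

For $\eps>0$ and $2\delta<r_1$ we now apply Lemma \ref{conformal} to $(g_1,f_1)$ and the positive function
\[
V=1-\chi(r/\delta)+\eps\,\chi(r/r_1)\,r^{-1/2},
\]
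which is extended by $1$ outside the tubular neighborhood. Let $(\hat g,\hat f)$ be the resulting pair. We check positivity in three regions.
\begin{itemize}
\item Outside $\{r<r_1\}$ the pair does not depend on $\delta$, and it converges to $(g,f)$ in $C^2$ as $\eps\to0$. We fix $\eps$ so that $\Ric(\hat g,\hat f)>0$ there.
\item For $2\delta\leq r\leq r_1$ we have $\Ric(g_1,f_1)>0$ and $LV>0$.
\item For $0<r\leq2\delta$ we have $LV\geq\frac\eps8r^{-5/2}-Cr^{-2}$. If $\delta$ is small, then $LV\geq\frac\eps{16}r^{-5/2}$ and $V\leq2\eps r^{-1/2}$. Together with \eqref{loss} this gives
\[
\Ric(\hat g,\hat f)\geq\Bigl(\frac1{32\kappa r^2}-\frac Cr\Bigr)g_1,
\]
which is positive for small $\delta$.
\end{itemize}

For $r\leq\delta$ we have $\hat g=b^2g_0$ and $\hat f=f_Z+(p-2)\log b$, where $b=\eps^{1/\kappa}r^{-\beta}$ and $\beta=1/(2\kappa)$. Note that $1+\lambda=1/(1-\beta)$. The coordinate $s=\int_0^rb\,dr=(1+\lambda)\,rb$ puts the pair into the stated form.
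\end{proof}

For the second step we consider pairs of the form \eqref{model} with arbitrary positive functions $h$, $b$ and $\phi$. We write a dot for the derivative $s\,\frac{d}{ds}$ and introduce the exponents
\[
x=\dot h/h,\qquad y=\dot b/b,\qquad z=\dot\phi/\phi,
\]
as well as the two polynomials
\begin{align*}
S&=(c-1)\,x+d\cdot y+2z-1,\\
Q&=(c-1)\,x(1-x)+d\cdot y(1-y)+2z(1-z).
\end{align*}

\begin{lem}\label{curvature}
Assume that $s/b\leq1$. Up to an error of norm at most $C\,s/b$, the tensor $s^2\Ric(\hat g,\hat f)$ is diagonal with respect to the splitting $\mathbb R\partial_s\oplus TS^{c-1}\oplus T\widehat Z$, with eigenvalues
\begin{equation}\label{eigen}
Q-\dot S,\qquad(c-2)\frac{s^2}{h^2}-xS-\dot x,\qquad-yS-\dot y .
\end{equation}
The constant $C$ depends only on $g_Z$, $f_Z$ and a bound for $|y|$ and $|z|$.
\end{lem}

\begin{proof}
First omit the contributions of $\Ric_{g_Z}$ and $f_Z$. By \eqref{weight} with $q=2$ and the formulas for warped products, $\Ric(\hat g,\hat f)$ is then diagonal with eigenvalues
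\begin{align*}
&-(c-1)\frac{h''}{h}-d\,\frac{b''}{b}-2\frac{\phi''}{\phi},\\
&-\frac{h''}{h}+(c-2)\frac{1-h'^2}{h^2}-\frac{h'}{h}\Bigl(d\,\frac{b'}{b}+2\frac{\phi'}{\phi}\Bigr),\\
&-\frac{b''}{b}-(d-1)\frac{b'^2}{b^2}-\frac{b'}{b}\Bigl((c-1)\frac{h'}{h}+2\frac{\phi'}{\phi}\Bigr).
\end{align*}
Substituting $sh'/h=x$ and $s^2h''/h=\dot x+x^2-x$, and likewise for $b$ and $\phi$, gives \eqref{eigen}. Two terms have been omitted. One is the tensor $\Ric(g_Z,f_Z)$ on $T\widehat Z$, whose norm is at most $C/b^2$. The other is the mixed term $(\phi'/\phi-b'/b)\,df_Z$ between $\partial_s$ and $T\widehat Z$, whose norm is at most $C/(sb)$.
\end{proof}

If $d=0$, the third eigenvalue is absent and the argument below applies unchanged. Since $Q$ is concave and $S$ is affine, the set
\[
\mathcal U=\{(x,y,z)\in\mathbb R^3\mid Q>0,\ S>0,\ y<0\}
\]
is open and convex. The model of Lemma \ref{cone} has the constant exponents
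\[
P_0=\bigl(1,\ -\lambda,\ \tfrac12(p-2)\lambda\bigr).
\]
Using $p=c+d$ we compute
\[
S(P_0)=(c-2)(1+\lambda),\qquad Q(P_0)=\lambda\bigl(c-2-\lambda(\kappa-c+2)\bigr).
\]
Both numbers are positive, because $c\geq3$ and $\lambda\kappa<1$. Hence $P_0\in\mathcal U$. Moreover the inequality
\begin{equation}\label{sphere}
xS<(c-2)(1+\lambda)^2
\end{equation}
holds at $P_0$. At the point $(0,0,\frac34)$ we have $S=\frac12$ and $Q=\frac38$. We can therefore fix $\eta>0$ such that
\[
P_1=P_0+(\eta,0,0)\qquad\text{and}\qquad P_2=(-\eta,-\eta,\tfrac34)
\]
lie in $\mathcal U$ and such that \eqref{sphere} holds on the segment $P_0P_1$. By convexity and compactness there is $\gamma>0$ with the following properties: on both segments $P_0P_1$ and $P_1P_2$ we have $Q\geq2\gamma$ and $-yS\geq2\gamma$, and on $P_0P_1$ the two sides of \eqref{sphere} differ by at least $2\gamma$.

Choose a smooth path $P\colon[0,\tau_*]\to\mathcal U$, constant near its ends, which consists of three stages:
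\begin{enumerate}
\item it runs along the segment from $P_0$ to $P_1$;
\item it rests at $P_1$ for a time $T$;
\item it runs along the segment from $P_1$ to $P_2$.
\end{enumerate}
The first and third stages are chosen independently of $T$, and so slowly that the derivatives of $S$, $x$ and $y$ along the path have absolute value at most $\gamma$.

Let $s_0>0$ be a small number in the range where Lemma \ref{cone} provides the form \eqref{model}, and put $s_*=s_0e^{-\tau_*}$. We redefine $h$, $b$ and $\phi$ on $[s_*,s_0]$ by keeping their values at $s_0$ and prescribing the exponents
\[
(x,y,z)=P(\tau),\qquad\tau=\log(s_0/s).
\]
As $P=P_0$ near $\tau=0$, this gives a smooth pair on $\widehat Y\setminus\{s<s_*\}$, which we again denote by $(\hat g,\hat f)$.

The first and third numbers in \eqref{eigen} are at least $\gamma$ throughout. For the second one we use that $s/h=1+\lambda$ at $\tau=0$ and that
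\[
\frac d{d\tau}\log\frac sh=x-1 .
\]
In the first two stages $x\geq1$. Hence $s/h\geq1+\lambda$, and the second number is at least $\gamma$ by the choice of $\gamma$. At the end of the second stage we have $s/h\geq e^{\eta T}$. During the third stage $s/h$ decreases at most by a factor independent of $T$, and $xS+\dot x$ is bounded independently of $T$. Since $c-2\geq1$, we can fix $T$ so large that the second number is at least $\gamma$ in this stage as well. None of these choices depends on $s_0$.

Because $y<0$, the function $b$ increases as $s$ decreases. On $[s_*,s_0]$ we thus have
\[
\frac sb\leq\frac{s_0}{b(s_0)}=A^{-1}s_0^{1+\lambda}.
\]
We finally choose $s_0$ so small that $s/b\leq 1$ and the error in Lemma \ref{curvature} is less than $\gamma$. Then $\Ric(\hat g,\hat f)>0$ on all of $X=Y\setminus\{s<s_*\}$.

The manifold $X$ is the complement of an open tubular neighborhood of $Z$, and its boundary consists of two faces. The face $F_0=X\cap\partial Y$ is totally geodesic by reflection invariance. The face $F_1=\{s=s_*\}$ has outward normal $-\partial_s$, so its principal curvatures are $-h'/h=-x/s_*$ and $-b'/b=-y/s_*$. At $P_2$ both equal $\eta/s_*$, and $F_1$ is strictly convex. By Lemma \ref{corner} the exterior of $Z$ is Ricci-convex. This proves Theorem \ref{technical}. \qed

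\end{document}
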